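\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\let\L\relax
\newcommand{\L}{\mathrm{L}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\APS}{\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\df}{\overset{\mathrm{def}}{=}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newenvironment{proof}{\noindent{\it Proof} : }{\hfill$\square$\smallskip}
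\numberwithin{equation}{section}

\begin{document}
\title{\bfseries Multipliers, root systems and approximation properties of noncommutative $\L^p$-spaces of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite center and real rank $r\geq 2$. We prove that $\L^p(\VN(\Gamma))$ fails the operator space approximation property whenever $|\frac1p-\frac12|>\frac{1}{2(h^\vee-1)}$, where $h^\vee\geq r+1$ is a dual Coxeter number. For $\SL_n(\Z)$ the bound is $\frac1{2n-2}$, asymptotically half of the known one, and we show that even the Banach space approximation property fails in this range. De la Salle asked whether $\L^p(\VN(\SL_{2d-1}(\Z)))$ has the operator space approximation property for all $|\frac1p-\frac12|\leq\frac1{2d}$. The answer is therefore negative for every $d\geq3$. We also deduce that the critical exponent for approximation by Schur multipliers is not determined by the real rank.
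\end{abstract}

\tableofcontents

\section{Introduction}

The approximation property (AP) of Banach spaces goes back to Grothendieck \cite{Gro}, and the first space without it was found by Enflo \cite{Enf}. Its counterpart for operator spaces is the operator space approximation property (OAP), which is stronger. For the noncommutative $\L^p$-space $\L^p(\VN(\Gamma))$ of a discrete group $\Gamma$, both hold when $p=2$. The set of exponents for which they persist is an invariant of the von Neumann algebra $\VN(\Gamma)$. It has been proposed as a way to distinguish the algebras of higher rank lattices, in the direction of Connes' rigidity conjecture, see \cite{Sal}.

Lafforgue and de la Salle \cite{LaS} proved that $\L^p(\VN(\SL_3(\Z)))$ fails the OAP if $|\frac1p-\frac12|>\frac14$. De Laat and de la Salle \cite{dLS2} obtained the same conclusion for $\SL_{2d-1}(\Z)$ if $|\frac1p-\frac12|>\frac1{2d}$, after a non-archimedean version in \cite{LaS}. For lattices in arbitrary higher rank simple Lie groups, de Laat \cite{dL}, building on \cite{HdL}, treated $p>12$, and this was improved to $p>10$ in \cite{dLS1}. In \cite[Question 1.1]{Sal}, de la Salle asks two questions on $\L^p(\VN(\SL_{2d-1}(\Z)))$. The first is whether it has the OAP for some $p\neq2$. The second is whether the known range is optimal, that is, whether the OAP holds for all $p$ such that
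\begin{equation}\label{question}
\Big|\frac1p-\frac12\Big|\leq\frac1{2d}.
\end{equation}

In this paper, we answer the second question negatively for every $d\geq3$. Let $G$ be a connected simple Lie group with finite center and real rank $r\geq2$. Let $h^\vee$ be the dual Coxeter number of its system of non-multipliable restricted roots (Section \ref{sec-roots}). Our main result, Theorem \ref{thm-main}, says that for any lattice $\Gamma$ of $G$ and any $1<p<\infty$ with
\begin{equation}\label{range}
\Big|\frac1p-\frac12\Big|>\frac1{2(h^\vee-1)},
\end{equation}
the space $\L^p(\VN(\Gamma))$ fails the OAP. Since $h^\vee\geq r+1$, the condition $|\frac1p-\frac12|>\frac1{2r}$ is always sufficient. For $\SL_{2d-1}(\R)$ the right hand side of \eqref{range} is $\frac1{4d-4}$. For the groups $\SL_n(\Z)$, we give a second and independent proof, which shows that the AP itself fails in the range \eqref{range} (Theorem \ref{thm-Banach}). For earlier results on Banach space approximation in noncommutative $\L^p$-spaces, which concern Schatten classes and their ultrapowers, we refer to \cite{Sza} and \cite{HuX}.

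Theorem \ref{thm-main} is best expressed with the following property, taken from \cite[Definition 2.2]{LaS}.

\begin{defi}\label{def-Schur}
A locally compact group $G$ has $\APS$ if there is a net $(\varphi_i)$ in the Fourier algebra $\mathrm{A}(G)$, converging to $1$ uniformly on compact sets, such that the Schur multipliers with symbols $(g,h)\mapsto\varphi_i(g^{-1}h)$ are uniformly completely bounded on the Schatten space $S^p(\L^2(G))$. We denote by $p(G)$ the supremum of the exponents $2\leq p<\infty$ for which this holds.
\end{defi}

We prove that $p(G)\leq2+\frac2{h^\vee-2}$. The table compares this upper bound with those of \cite{LaS,dLS1,dLS2}.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
G&\SL_4(\R)&\SL_5(\R)&\SL_n(\R)&\mathrm{Sp}_4(\R)&\text{split }\mathrm{G}_2\\ \hline
\text{earlier bound}&4&3&2+\frac{2}{\lfloor(n-1)/2\rfloor}&10&4\\
\text{new bound}&3&\frac83&2+\frac2{n-2}&4&3
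\end{array}
\]
Lai and Liu \cite[Theorem 1.1]{LaL} recently proved that $p(\SL_3(\R))=4$, so our bound is attained for this group. A conjecture of Parcet, in the form quoted in \cite[Section 1]{LaL}, predicts the value $4$ in real rank two. The split group of type $\mathrm{G}_2$ is a counterexample (Corollary \ref{cor-rank}). The exponent $2+\frac2{n-2}$ already occurs in the rigidity theorem of Parcet, Ricard and de la Salle \cite{PRS}, for symbols on $\SL_n(\R)$ which depend only on a matrix norm. That theorem does not decide $\APS$, since averaging only produces bi-invariant symbols.

We follow the strategy used by Arhancet and Kriegler \cite{ArK} to find operators far from all decomposable operators: project every approximant onto the multipliers, then look for an obstruction in the behaviour of the symbols at infinity. For completely bounded maps, this projection originates in an averaging argument of Haagerup \cite{Haa}, and the consequence that we need is already in \cite{LaS}. For bounded maps, a projection is available on abelian groups, see \cite{ArV} and \cite[Section 6.7]{ArK}. We apply it on the two-sided cosets of abelian subgroups of $\SL_n(\Z)$.

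The obstruction is obtained by a walk to infinity with summable errors, as in the work of Lafforgue \cite{Laf}. In \cite{LaS} and \cite{dLS2}, a step takes place in a copy of $\SL_{d+1}$, and a group about twice as large is needed to chain the steps. Our new ingredient is a step along a simple coroot $H_\alpha$ which uses simultaneously all the decompositions of $\alpha$ as a sum of two roots. We compute its effect only asymptotically, deep inside the Weyl chamber, and for this reason one argument covers all root systems. In the discrete setting, the idea of modifying a product of averages over root subgroups, one Heisenberg subgroup at a time, is due to Oppenheim \cite{Opp}. The final trace argument is the classical one of \cite{Gro,Enf,Dav}.

Here is the plan. Section \ref{sec-prelim} states the results that we quote and counts decompositions of roots. Section \ref{sec-Lie} proves Theorem \ref{thm-main} and its corollaries. Section \ref{sec-Banach}, which does not depend on Section \ref{sec-Lie}, proves Theorem \ref{thm-Banach}.

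\section{Preliminaries}\label{sec-prelim}

\subsection{Noncommutative $\L^p$-spaces and approximation properties}

\paragraph{Symbols.} Let $\Gamma$ be a discrete group. Its von Neumann algebra $\VN(\Gamma)$ is generated by the left translations $\lambda_s$ and carries the trace $\tau$ with $\tau(\lambda_s)=\delta_{s,e}$. Suppose $1<p<\infty$ and $\frac1p+\frac1{p^*}=1$. We identify the dual of $\L^p(\VN(\Gamma))$ with $\L^{p^*}(\VN(\Gamma))$ through $\langle x,y\rangle=\tau(xy)$. To a bounded operator $T$ on $\L^p(\VN(\Gamma))$ we attach the function
\begin{equation}\label{symbol}
\varphi_T(s)\df\tau\big(T(\lambda_s)\lambda_s^*\big),\qquad s\in\Gamma.
\end{equation}
This is the symbol of the projection of $T$ onto the Fourier multipliers, in the cases where this projection is defined \cite[Section 4.2]{ArK}.

\paragraph{Approximation properties.} A Banach space $X$ has the AP if $\Id_X$ is a limit of finite rank operators, uniformly on compact sets. If $X^*$ has the AP then so does $X$ \cite{Gro}. An operator space $X$ has the OAP if there are finite rank operators $T_i$ such that $\Id\otimes T_i$ converges pointwise to the identity on $\mathcal{K}(\ell^2)\otimes_{\min}X$. The completely bounded approximation property implies the OAP, which implies the AP.

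An element of the Banach space projective tensor product $X\hat\otimes X^*$ can be written $\xi=\sum_ix_i\otimes y_i$ with $x_i\to0$ and $\sum_i\norm{y_i}<\infty$. So the functional $T\mapsto\langle T,\xi\rangle\df\sum_i\langle Tx_i,y_i\rangle$ is continuous for uniform convergence on compact sets. If it vanishes on all rank one operators but not at $\Id_X$, then $X$ fails the AP.

\subsection{Schur multipliers}

Suppose $1<p<\infty$. Let $\Omega$ be a $\sigma$-finite measure space and $S^p_\Omega\df S^p(\L^2(\Omega))$. For $m\in\L^\infty(\Omega\times\Omega)$, the Schur multiplier $M_m$ multiplies integral kernels by $m$. If $\varphi$ is a bounded continuous function on a second countable locally compact group $G$, we write $\norm{\varphi}_{p,\mathrm{cb}}$ for the completely bounded norm on $S^p_G$ of the Schur multiplier with symbol $\varphi(g^{-1}h)$.

For a bounded continuous symbol and a $\sigma$-finite Radon measure of full support, the completely bounded norm is the supremum of the completely bounded norms of the finite submatrices \cite[Theorem 1.19]{LaS}. Rectangular submatrices with repeated rows or columns are allowed, see \cite[Proposition 2.4]{LaL}. It follows that $\norm{\varphi}_\infty\leq\norm{\varphi}_{p,\mathrm{cb}}$ and that averaging two-sided translates of $\varphi$ does not increase $\norm{\varphi}_{p,\mathrm{cb}}$. It also follows that, if $\Omega$ is a compact box of a Euclidean space and $a,b\colon\Omega\to G$ are continuous, then
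\begin{equation}\label{restriction}
\norm{M_m}_{S^p_\Omega\to S^p_\Omega}\leq\norm{\varphi}_{p,\mathrm{cb}}\quad\text{for}\quad m(\omega,\omega')=\varphi\big(a(\omega)b(\omega')\big).
\end{equation}

The three assertions below are Proposition 2.3, Theorem 2.5 and Corollary 3.13 of \cite{LaS}.

\begin{thm}\label{thm-LaS}
Let $G$ be a second countable locally compact group and let $\Gamma$ be a lattice of $G$. Suppose $1<p<\infty$.
\begin{enumerate}
\item The property $\APS$ passes to closed subgroups and is unchanged if $p$ is replaced by $p^*$.
\item The group $G$ has $\APS$ if and only if $\Gamma$ has it.
\item If $\L^p(\VN(\Gamma))$ has the OAP, then $\Gamma$ has $\APS$.
\end{enumerate}
\end{thm}

\subsection{Root systems and split subgroups}\label{sec-roots}

Let $\Sigma$ be a reduced irreducible root system of rank $r\geq2$, with a choice of positive roots $\Sigma^+$. We denote by $H_\alpha$ the coroot of $\alpha$. If $\tilde\alpha$ is the highest root, the dual Coxeter number is $h^\vee\df1+\frac12\sum_{\beta\in\Sigma^+}\beta(H_{\tilde\alpha})$. Its values are
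\[
\begin{array}{c|ccccccccc}
\Sigma&\mathrm{A}_r&\mathrm{B}_r&\mathrm{C}_r&\mathrm{D}_r\ (r\geq4)&\mathrm{E}_6&\mathrm{E}_7&\mathrm{E}_8&\mathrm{F}_4&\mathrm{G}_2\\ \hline
h^\vee&r+1&2r-1&r+1&2r-2&12&18&30&9&4
\end{array}
\]
and in particular $h^\vee\geq r+1$.

\begin{lemma}\label{lem-roots}
For any $\alpha\in\Sigma$, there are at least $h^\vee-2$ unordered pairs of roots with sum $\alpha$.
\end{lemma}

\begin{proof}
The Weyl group is transitive on the roots of a given length. If $\alpha$ is long, we can therefore take $\alpha=\tilde\alpha$. Any other positive root satisfies $\beta(H_\alpha)\in\{0,1\}$, so exactly $2h^\vee-4$ positive roots satisfy $\beta(H_\alpha)=1$. For each of them, $\alpha-\beta=-s_\alpha(\beta)$ is a root. This gives $h^\vee-2$ pairs.

For short roots, we use the usual coordinates. In $\mathrm{B}_r$, the root $e_1$ is the sum of the $2r-2$ pairs $\{e_1\pm e_j,\mp e_j\}$. In $\mathrm{C}_r$, the root $e_1+e_2$ is the sum of the $2r-4$ pairs $\{e_1\pm e_j,e_2\mp e_j\}$ with $j\geq3$, of $\{2e_1,e_2-e_1\}$ and of $\{2e_2,e_1-e_2\}$. In $\mathrm{F}_4$, the root $e_1$ is the sum of six pairs of $\mathrm{B}_4$ and of the four pairs $\{\frac12(1,\sigma),\frac12(1,-\sigma)\}$ with $\sigma\in\{\pm1\}^3$. In $\mathrm{G}_2$, with simple roots $\alpha$ (short) and $\beta$, take $\{(j+1)\alpha+\beta,-j\alpha-\beta\}$ for $j=0,1,2$.
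\end{proof}

Let now $G$ be a connected simple Lie group with finite center and real rank $r\geq2$. The restricted roots $\alpha$ such that $2\alpha$ is not a restricted root form a reduced irreducible system $\Sigma$ of rank $r$. We write $h^\vee(G)$ for its dual Coxeter number. For example, $h^\vee(\SL_n(\R))=n$. By the theorem of Borel and Tits \cite[Th\'eor\`eme 7.2]{BoT}, the adjoint algebraic group of $G$ has an $\R$-split subgroup with root system $\Sigma$. We take the identity component of the inverse image of its real points. This gives a closed connected subgroup of $G$ which is simple and split, has finite center, and has root system $\Sigma$.

\section{Completely bounded multipliers on simple Lie groups}\label{sec-Lie}

In this section, we prove our main result. We first estimate averages of a Schur multiplier on a family of parallel quadrics. Then we realize these quadrics, up to a small error, as level sets of bi-invariant functions on the group.

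\subsection{Averages of Schur multipliers on quadrics}

Fix an integer $k\geq1$ and let $\Omega\df[0,1]^k\times[-k-3,k+3]$. For $\omega=(s,c)$ and $\omega'=(t,c')$ in $\Omega$, put
\[
u(\omega,\omega')\df c-c'+\langle s,t\rangle.
\]
If $m$ is continuous on $\Omega\times\Omega$ and $|v|\leq1$, consider the following average of $m$ on the set $\{u=v\}$:
\[
\overline m(v)\df\int_{[0,1]^{2k+1}}m\big((s,c),(t,c+\langle s,t\rangle-v)\big)\dd s\dd t\dd c.
\]
The next lemma is a flat version of the H\"older estimates of \cite{LaS} and \cite{dLS2}.

\begin{lemma}\label{lem-Holder}
Suppose $2+\frac2k<p<\infty$. There exist $C>0$ and $0<\gamma\leq1$ such that, for any continuous function $m$ on $\Omega\times\Omega$ and any $v,v'\in[0,\frac12]$,
\[
|\overline m(v)-\overline m(v')|\leq C|v-v'|^\gamma\norm{M_m}_{S^p_\Omega\to S^p_\Omega}.
\]
\end{lemma}

\begin{proof}
Since $\frac{k(p-2)}2>1$, we can choose $0<\gamma\leq1$ with $\frac{k(p-2)}2-\gamma p>1$. Let $\rho$ be a smooth probability density supported in $[-\frac12,\frac12]$ and let $h(x)\df\rho(x-v)-\rho(x-v')$. The function $h$ is supported in $[-1,1]$, and $\hat h(\lambda)=\int h(x)\e^{-\ii\lambda x}\dd x$ satisfies
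\[
|\hat h(\lambda)|\leq\min\big(2,|\lambda||v-v'|\big)\leq2|\lambda|^\gamma|v-v'|^\gamma.
\]
Let $P\df2k+6$ and let $h_P$ be the $P$-periodization of $h$. Consider the operator $B$ on $\L^2(\Omega)$ with kernel $h_P(u(\omega,\omega'))$. A Fourier series expansion in the last variable shows that $B$ is unitarily equivalent to $\bigoplus_{j\neq0}\hat h(\lambda_j)O_{\lambda_j}$. Here $\lambda_j=\frac{2\pi j}P$ and $O_\lambda$ is the operator on $\L^2([0,1]^k)$ with kernel $\e^{\ii\lambda\langle s,t\rangle}$.

We have $\norm{O_\lambda}_{S^2}=1$, and Plancherel's theorem gives $\norm{O_\lambda}\leq(2\pi/|\lambda|)^{k/2}$. Hence $\norm{O_\lambda}_{S^p}^p\leq(2\pi/|\lambda|)^{k(p-2)/2}$. By the choice of $\gamma$, summing over $j$ yields $\norm{B}_{S^p}\leq C|v-v'|^\gamma$, with $C$ independent of $\rho$.

The kernel $(\omega,\omega')\mapsto1_{[0,1]}(c)$ defines a rank one operator of norm $\sqrt P$. On its support, we have $-k-3\leq u\leq P-2$, so that $h_P(u)=h(u)$. Pairing this operator with $M_m(B)$, we obtain
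\[
\Big|\int_{-1}^1\overline m(x)h(x)\dd x\Big|=\Big|\int_{\Omega\times\Omega}1_{[0,1]}(c)\,m\,h_P(u)\dd\omega\dd\omega'\Big|\leq\sqrt P\,\norm{M_m}_{S^p_\Omega\to S^p_\Omega}\norm{B}_{S^p}.
\]
The function $\overline m$ is continuous, so it remains to let the support of $\rho$ shrink to $\{0\}$.
\end{proof}

\subsection{A step along a simple coroot}\label{sec-step}

Throughout this subsection, $G$ is a connected simple Lie group with finite center, which is split and of rank at least $2$. We put $k\df h^\vee(G)-2\geq1$.

\paragraph{Notation.} Fix a Cartan involution $\vartheta$ of the Lie algebra $\mathfrak g$, with maximal compact subgroup $K$. Write $\mathfrak g=\mathfrak n^-\oplus\mathfrak a\oplus\mathfrak n^+$, where $\mathfrak a$ is a Cartan subspace and $\mathfrak n^\pm=\bigoplus_{\beta\in\Sigma^+}\mathfrak g_{\pm\beta}$. The root spaces are lines. They are orthogonal for the Euclidean norm $|\cdot|$ defined by $\vartheta$ and the Killing form. Let $\Delta$ be the set of simple roots, and define the depth of $H\in\mathfrak a$ by $\dep(H)\df\min_{\beta\in\Delta}\beta(H)$. If $\dep(H)\geq0$, then
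\begin{equation}\label{contraction}
\norm{\Ad(\e^H)|_{\mathfrak n^-}}\leq\e^{-\dep(H)}\quad\text{and}\quad\norm{\Ad(\e^{-H})|_{\mathfrak n^+}}\leq\e^{-\dep(H)}.
\end{equation}

Let $\alpha\in\Delta$. Choose $E\in\mathfrak g_\alpha$ such that $(E,H_\alpha,F)$ is an $\mathfrak{sl}_2$-triple, where $F=-\vartheta E$. The element $w\df\exp(\frac\pi2(E-F))$ belongs to $K$ and acts on $\mathfrak a$ as the reflection $s_\alpha$. Let $\mathfrak n_\alpha^\pm$ be the sum of the spaces $\mathfrak g_{\pm\beta}$ for $\beta\in\Sigma^+\setminus\{\alpha\}$. Since $\alpha$ is simple, $\Ad(w)$ preserves $\mathfrak n_\alpha^+$.

In a pair of roots with sum $\alpha$, one root is positive, the other is negative, and neither is $\pm\alpha$. So Lemma \ref{lem-roots} gives distinct positive roots $\beta_1,\ldots,\beta_k$ with $\mathfrak g_{\beta_i}\subset\mathfrak n_\alpha^+$ and $\mathfrak g_{\alpha-\beta_i}\subset\mathfrak n_\alpha^-$. As $\mathfrak g$ is split, we have $[\mathfrak g_{\beta_i},\mathfrak g_{\alpha-\beta_i}]=\mathfrak g_\alpha$. Choose $X_i\in\mathfrak g_{\beta_i}$ and $Y_i\in\mathfrak g_{\alpha-\beta_i}$ with $[X_i,Y_i]=E$. Put $X(s)\df\sum_is_iX_i$ and $Y(t)\df\sum_it_iY_i$. If $i\neq j$, the bracket $[X_i,Y_j]$ has weight $\alpha+\beta_i-\beta_j\neq\alpha$. Therefore
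\begin{equation}\label{bracket}
\text{the $\mathfrak g_\alpha$-component of }[X(s),Y(t)]\text{ is }\langle s,t\rangle E.
\end{equation}
For $\eta>0$, define $a_\eta,b_\eta\colon\Omega\to G$ by
\[
a_\eta(s,c)\df\e^{\eta^2cE}\,\e^{\eta X(s)},\qquad b_\eta(t,c')\df\e^{\eta Y(t)}\,\e^{-\eta^2c'E}\,w.
\]

\begin{lemma}\label{lem-step}
There exist $C,\eta_0>0$ with the following property. Let $\psi\colon G\to\C$ be a $K$-bi-invariant function such that
\begin{equation}\label{Lipschitz}
|\psi(\e^Xg\,\e^Y)-\psi(g)|\leq|X|+|Y|,\qquad g\in G,\ X,Y\in\mathfrak g.
\end{equation}
Suppose $0<\eta\leq\eta_0$, and let $H\in\mathfrak a$ satisfy $\dep(H)\geq3\log\frac1\eta$. If $\omega,\omega'\in\Omega$ and $u=u(\omega,\omega')\geq\eta^{1/2}$, then
\[
\Big|\psi\big(\e^Ha_\eta(\omega)b_\eta(\omega')\e^H\big)-\psi\big(\e^{2H+\log(\eta^2u)H_\alpha}\big)\Big|\leq C\eta^{1/2}.
\]
\end{lemma}

\begin{proof}
The center of $G$ is contained in $K$, so $\psi$ factors through $\Ad(G)$. We can thus compute in this linear group, where our $\mathfrak{sl}_2$-triple integrates to a homomorphism defined on $\SL_2(\R)$. All the estimates below are uniform in $\omega,\omega'\in\Omega$.

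Put $x\df\e^{\eta X(s)}$, $y\df\e^{\eta Y(t)}$ and $g\df\e^{\eta^2cE}xy\,\e^{-\eta^2c'E}$, so that $a_\eta(\omega)b_\eta(\omega')=gw$. The Baker--Campbell--Hausdorff formula gives
\[
y^{-1}gx^{-1}=\exp\Big(\eta^2\big((c-c')E+[X(s),Y(t)]\big)+O(\eta^3)\Big).
\]
We have $\mathfrak g=\mathfrak n_\alpha^-\oplus\R E\oplus\mathfrak a\oplus\R F\oplus\mathfrak n_\alpha^+$. The product of the exponentials of the five components is a chart near the identity, which agrees with $\exp$ to first order. Using \eqref{bracket}, we obtain for small $\eta$
\begin{equation}\label{chart}
g=y\,\e^{Y'}\,\e^{qE}\,\e^{A}\,\e^{q'F}\,\e^{X'}x,\qquad q=\eta^2u+O(\eta^3),
\end{equation}
where $Y'\in\mathfrak n_\alpha^-$, $A\in\mathfrak a$, $q'\in\R$ and $X'\in\mathfrak n_\alpha^+$ are all $O(\eta^2)$. Since $u\geq\eta^{1/2}$, we have $q=\eta^2u(1+O(\eta^{1/2}))$. So, if $\eta_0$ is small enough,
\begin{equation}\label{size-q}
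\tfrac12\eta^{5/2}\leq q\leq1\quad\text{and}\quad\log q=\log(\eta^2u)+O(\eta^{1/2}).
\end{equation}

In $\SL_2(\R)$, we have the identity
\[
\begin{bmatrix}1&q\\0&1\end{bmatrix}\begin{bmatrix}0&1\\-1&0\end{bmatrix}
=\begin{bmatrix}1&0\\1/q&1\end{bmatrix}\begin{bmatrix}-q&0\\0&-1/q\end{bmatrix}\begin{bmatrix}1&-1/q\\0&1\end{bmatrix}.
\]
It reads $\e^{qE}w=\e^{F/q}\,w^2\,\e^{(\log q)H_\alpha}\,\e^{-E/q}$. We multiply \eqref{chart} by $w$ on the right and move $w$ next to $\e^{qE}$. Recall that $\Ad(w^{-1})$ preserves $\mathfrak n_\alpha^+$, sends $F$ to $-E$ and sends $A$ to $A'\df s_\alpha A$. We get
\[
gw=n^-\,w^2\,\e^{(\log q)H_\alpha+A'}\,n^+,
\]
where
\[
n^-=y\,\e^{Y'}\e^{F/q}\quad\text{and}\quad n^+=\exp\big(-(q^{-1}\e^{-\alpha(A')}+q')E\big)\,\big(w^{-1}\e^{X'}w\big)\,\big(w^{-1}xw\big).
\]
By \eqref{size-q}, $n^\pm$ is a product of three exponentials of elements of $\mathfrak n^\pm$ of norm $O(\eta^{-5/2})$. Since $w^2$ centralizes $\mathfrak a$,
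\[
\e^Hgw\,\e^H=\big(\e^Hn^-\e^{-H}\big)\,w^2\,\e^{2H+(\log q)H_\alpha+A'}\,\big(\e^{-H}n^+\e^H\big).
\]
We have $\e^{-\dep(H)}\leq\eta^3$. By \eqref{contraction}, each of the two outer factors is a product of three exponentials of elements of norm $O(\eta^{1/2})$. By \eqref{Lipschitz}, removing them changes the value of $\psi$ by $O(\eta^{1/2})$. The factor $w^2$ belongs to $K$ and can then be removed. Finally, \eqref{Lipschitz} and \eqref{size-q} allow us to delete $A'$ and to replace $\log q$ by $\log(\eta^2u)$, again with an error $O(\eta^{1/2})$.
\end{proof}

\paragraph{Regularization.} Fix a smooth, compactly supported and $K$-bi-invariant probability density $\chi$ on $G$. For a bounded continuous function $\varphi$ on $G$, let
\[
\varphi^\sharp(g)\df\int_{G\times G}\chi(x)\chi(y)\varphi(xgy)\dd x\dd y.
\]
This function is $K$-bi-invariant and $\norm{\varphi^\sharp}_{p,\mathrm{cb}}\leq\norm{\varphi}_{p,\mathrm{cb}}$. A left or right translation by $\e^X$ moves $\chi$ by at most $C_\chi|X|$ in $\L^1(G)$, for some constant $C_\chi$. Hence $\varphi^\sharp$ satisfies \eqref{Lipschitz} with the right hand side multiplied by $C_\chi\norm{\varphi}_\infty$.

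\begin{prop}\label{prop-step}
Suppose $2+\frac2k<p<\infty$. There exist $C,\varepsilon,D_0>0$ such that, for any bounded continuous function $\varphi$ on $G$, any $\alpha\in\Delta$ and any $Z\in\mathfrak a$ with $\dep(Z)\geq D_0$,
\[
\big|\varphi^\sharp(\e^{Z+H_\alpha})-\varphi^\sharp(\e^Z)\big|\leq C\e^{-\varepsilon\,\dep(Z)}\norm{\varphi}_{p,\mathrm{cb}}.
\]
\end{prop}

\begin{proof}
We can assume $\norm{\varphi}_{p,\mathrm{cb}}=1$. Let $D\df\dep(Z)$ and $\eta\df\e^{-D/14}$. We take $D_0$ so large that $\eta\leq\eta_0$ and $\e\,\eta^{1/2}\leq\frac12$. Define $H$ by $2H=Z-\frac52(\log\eta)H_\alpha=Z+\frac{5D}{28}H_\alpha$. Since $\beta(H_\alpha)\geq-3$ for any root $\beta$, we have
\[
\dep(H)\geq\tfrac12\big(D-\tfrac{15}{28}D\big)\geq\tfrac3{14}D=3\log\tfrac1\eta.
\]
Consider the symbol $m(\omega,\omega')\df\varphi^\sharp\big(\e^Ha_\eta(\omega)\,b_\eta(\omega')\e^H\big)$. By \eqref{restriction}, $M_m$ is a contraction on $S^p_\Omega$. Let $v\df\eta^{1/2}$ and $v'\df\e\,\eta^{1/2}$. Then $2H+\log(\eta^2v)H_\alpha=Z$ and $2H+\log(\eta^2v')H_\alpha=Z+H_\alpha$. Averaging the estimate of Lemma \ref{lem-step}, we obtain
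\[
\overline m(v)=\varphi^\sharp(\e^Z)+O(\eta^{1/2})\quad\text{and}\quad\overline m(v')=\varphi^\sharp(\e^{Z+H_\alpha})+O(\eta^{1/2}).
\]
Lemma \ref{lem-Holder} gives $|\overline m(v)-\overline m(v')|=O(\eta^{\gamma/2})$. The result follows with $\varepsilon=\frac\gamma{28}$.
\end{proof}

\subsection{Failure of the operator space approximation property}

\begin{thm}\label{thm-main}
Let $G$ be a connected simple Lie group with finite center and real rank $r\geq2$. Suppose $1<p<\infty$ and
\[
\Big|\frac1p-\frac12\Big|>\frac1{2(h^\vee(G)-1)}.
\]
Then $G$ does not have $\APS$, and $\L^p(\VN(\Gamma))$ fails the OAP for any lattice $\Gamma$ of $G$. In particular, these conclusions hold if $|\frac1p-\frac12|>\frac1{2r}$.
\end{thm}

\begin{proof}
By Theorem \ref{thm-LaS}, it suffices to prove the assertion on $G$, and we can assume $p>2$. By the same theorem and Section \ref{sec-roots}, we can assume that $G$ is split. With $k=h^\vee(G)-2$, the hypothesis becomes $p>2+\frac2k$.

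Let $H_0$ be the sum of the positive coroots. It satisfies $\beta(H_0)=2$ for any $\beta\in\Delta$, and it is a sum of simple coroots, with repetitions. So we can pass from $jH_0$ to $(j+1)H_0$ by adding a fixed number of simple coroots, and all the intermediate points have depth at least $2j-O(1)$. By Proposition \ref{prop-step}, there are $C$ and $j_0$, independent of $\varphi$, such that
\[
\big|\varphi^\sharp(\e^{(j+1)H_0})-\varphi^\sharp(\e^{jH_0})\big|\leq C\e^{-2\varepsilon j}\norm{\varphi}_{p,\mathrm{cb}},\qquad j\geq j_0.
\]
If $\varphi\in\mathrm{A}(G)$, then $\varphi$ and $\varphi^\sharp$ vanish at infinity. Summing these inequalities, we get
\[
|\varphi^\sharp(\e^{jH_0})|\leq C'\e^{-2\varepsilon j}\norm{\varphi}_{p,\mathrm{cb}},\qquad j\geq j_0.
\]
Suppose that $(\varphi_i)$ is a net as in Definition \ref{def-Schur}. Since $\chi$ has compact support, $\varphi_i^\sharp$ converges to $1$ pointwise. Hence $1\leq C'\e^{-2\varepsilon j}\sup_i\norm{\varphi_i}_{p,\mathrm{cb}}$ for all $j\geq j_0$, which is absurd.
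\end{proof}

Since $h^\vee(\SL_{2d-1}(\R))=2d-1$, we obtain the answer to the second question of de la Salle.

\begin{cor}\label{cor-question}
Let $d\geq3$. The space $\L^p(\VN(\SL_{2d-1}(\Z)))$ fails the OAP for all $p$ in the non-empty part of the range \eqref{question} defined by
\[
\frac1{4d-4}<\Big|\frac1p-\frac12\Big|\leq\frac1{2d}.
\]
\end{cor}

\begin{cor}\label{cor-rank}
The exponent $p(G)$ of a connected simple Lie group is not a function of its real rank.
\end{cor}

\begin{proof}
By \cite[Theorem 1.1]{LaL}, the group $\SL_3(\R)$ has $\APS$ exactly when $\frac43\leq p\leq4$. The split adjoint group $G$ of type $\mathrm{G}_2$ also has real rank two. It satisfies $h^\vee(G)=4$, so $p(G)\leq3$.
\end{proof}

\begin{remark}\normalfont
We do not prove that the range \eqref{range} is optimal, and we do not answer the first question of de la Salle. By \cite[Theorem 1.3]{Sal}, the OAP for $\L^p(\VN(\SL_{2d-1}(\Z)))$ at a single $p\neq2$ would imply a form of the Kakeya conjecture in $\R^d$.
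\end{remark}

\section{Bounded operators and the groups $\SL_n(\Z)$}\label{sec-Banach}

In this section, we remove complete boundedness in the case of $\SL_n(\Z)$. Theorem \ref{thm-LaS} is then unavailable, so we work inside the lattice and use only its abelian subgroups. All functions and measures on discrete groups are finitely supported, except the symbols $\varphi_T$. We denote the $\ell^1$-norm by $\norm{\cdot}_1$.

\subsection{Projecting along abelian subgroups}

Let $\Gamma$ be a discrete group and suppose $2<p<\infty$. For $f\colon\Gamma\to\C$, put
\[
\mathcal D(f)\df\sum_{s\in\Gamma}f(s)\,\lambda_s\otimes\lambda_s^*\in\L^p(\VN(\Gamma))\hat\otimes\L^{p^*}(\VN(\Gamma)),\qquad\norm{f}_\pi\df\norm{\mathcal D(f)}.
\]
With the notation \eqref{symbol}, we have $\langle T,\mathcal D(f)\rangle=\sum_sf(s)\varphi_T(s)$. The third assertion below is the predual form of the projection onto the multipliers of an abelian group.

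\begin{lemma}\label{lem-projection}
\begin{enumerate}
\item We have $\norm{\mu*f*\nu}_\pi\leq\norm{f}_\pi\leq\norm{f}_1$ for any probability measures $\mu,\nu$.
\item The norm $\norm{\cdot}_\pi$ is invariant under the anti-automorphisms of $\Gamma$.
\item If $f$ and $g$ are supported in an abelian subgroup $A$, their pointwise product satisfies
\[
\norm{fg}_\pi\leq\|\hat f\|_{\L^p(\hat A)}\,\|\hat g\|_{\L^{p^*}(\hat A)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. The second inequality is clear. The tensor $\mathcal D(\delta_s*f*\delta_t)$ is the image of $\mathcal D(f)$ under the tensor product of the isometries $x\mapsto\lambda_sx\lambda_t$ and $y\mapsto\lambda_t^*y\lambda_s^*$. The first inequality follows by convexity.

2. An anti-automorphism of $\Gamma$ induces a trace preserving $*$-anti-automorphism of $\VN(\Gamma)$. This map is isometric on both factors.

3. By orthogonality of characters,
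\[
\mathcal D(fg)=\int_{\hat A}\Big(\sum_s\zeta(s)f(s)\lambda_s\Big)\otimes\Big(\sum_t\overline{\zeta(t)}g(t)\lambda_t^*\Big)\dd\zeta.
\]
The inclusion $\L^\infty(\hat A)=\VN(A)\subset\VN(\Gamma)$ preserves the traces. So, for each $\zeta$, the two factors have norms $\|\hat f\|_p$ and $\|\hat g\|_{p^*}$.
\end{proof}

\begin{lemma}\label{lem-paraboloid}
Let $k\geq1$ and suppose $2+\frac2k<p<\infty$. There exist $C>0$ and $0<\varepsilon\leq1$ with the following property. Let $u_1,\ldots,u_k,z$ be a basis of a free abelian subgroup of $\Gamma$, let $\sigma_1,\ldots,\sigma_k\in\{\pm1\}$ and let $N\geq1$ be an integer. Let $\nu$ be the law of
\[
\prod_{m=1}^ku_m^{t_m}z^{\sigma_mt_m(t_m-1)/2},\qquad t\text{ uniform in }\{0,\ldots,N-1\}^k,
\]
and let $U_N$ be the uniform probability measure on $\{z^j:0\leq j<N\}$. Then $\norm{\nu*(U_N-U_{2N})}_\pi\leq CN^{-\varepsilon}$.
\end{lemma}

\begin{proof}
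Identify the subgroup with $\Z^k\times\Z$ and put $f\df\nu*(U_N-U_{2N})$. For $\xi\in\T^k$ and $0<|\theta|\leq\frac12$, we have
\[
|\hat f(\xi,\theta)|=\frac{\sin^2(\pi N\theta)}{N|\sin(\pi\theta)|}\prod_{m=1}^k|S(\xi_m,\sigma_m\theta)|,\qquad S(x,\theta)\df\frac1N\sum_{t=0}^{N-1}\e^{2\pi\ii(xt+\theta t(t-1)/2)}.
\]
Let $J(v)\df\min(v,\frac1v)$. The first factor is at most $5J(N|\theta|)$. Van der Corput's second derivative test \cite[Theorem 5.9]{Tit} bounds an exponential sum of length $N$, whose phase has constant second derivative $\theta$, by $C(N|\theta|^{1/2}+|\theta|^{-1/2})$. Hence
\[
|S(x,\theta)|^2\leq\frac{C}{N\,J(N|\theta|)}.
\]
Moreover, $|S|\leq1$ and $\int_\T|S(x,\theta)|^2\dd x=\frac1N$. Choose $\kappa$ with $1<\kappa<p-1$ and $2\kappa\leq k(p-2)$. Then
\[
\int_{\T^k}\prod_m|S(\xi_m,\sigma_m\theta)|^p\dd\xi\leq N^{-k}\sup_x|S(x,\theta)|^{2\kappa}\leq CN^{-k-\kappa}J(N|\theta|)^{-\kappa}.
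\]
Integrating in $\theta$, we get
\[
\|\hat f\|_p^p\leq CN^{-k-\kappa-1}\int_0^\infty J(v)^{p-\kappa}\dd v,
\]
and the last integral is finite since $p-\kappa>1$.

The support of $f$ is contained in $[-N,N]^k\times[-(k+2)N^2,(k+2)N^2]$. The de la Vall\'ee Poussin kernel whose coefficients equal $1$ on $[-M,M]$ has $\L^1$-norm $O(1)$ and $\L^\infty$-norm $O(M)$, hence $\L^{p^*}$-norm $O(M^{1/p})$. A product of $k+1$ such kernels provides a function $g$ with $fg=f$ and $\|\hat g\|_{p^*}\leq CN^{(k+2)/p}$. Lemma \ref{lem-projection} now gives the result with $\varepsilon=\frac{\kappa-1}p$.
\end{proof}

\subsection{Enlarging one entry}

From now on, $\Gamma=\SL_n(\Z)$ with $n\geq3$, $k=n-2$ and $2+\frac2k<p<\infty$. We fix $\varepsilon$ as in Lemma \ref{lem-paraboloid}. Implicit constants depend only on $n$ and $p$. For $i\neq j$, let $e_{ij}(t)$ be the elementary matrix with entry $t$ in position $(i,j)$. The matrices $e_{ij}(t)$ and $e_{i'j'}(t')$ commute if $j\neq i'$ and $j'\neq i$. For an integer $c\geq0$, let $U_{ij}(c)$ be the uniform probability measure on $\{e_{ij}(t):0\leq t<2^c\}$.

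\begin{lemma}\label{lem-entry}
Let $i\neq j$, let $1\leq\ell\leq c$ be integers and let $L,R$ be probability measures on $\Gamma$. Suppose that for each $m\notin\{i,j\}$ we are given $x_m,y_m\in\Gamma$ such that
\begin{enumerate}
\item $\{x_m,y_m\}=\{e_{im}(2^a),e_{mj}(2^b)\}$ for some integers $a,b\geq0$, depending on $m$, with $a+b=c-\ell$,
\item $\norm{L*\delta_{x_m}-L}_1\leq2n4^{-\ell}$ and $\norm{\delta_{y_m}*R-R}_1\leq2n4^{-\ell}$.
\end{enumerate}
Then $\norm{L*\big(U_{ij}(c)-U_{ij}(c+1)\big)*R}_\pi\lesssim2^{-\varepsilon\ell}$.
\end{lemma}

\begin{proof}
Let $N\df2^\ell$ and $z\df e_{ij}(2^{c-\ell})$. We have $x_my_m=y_mx_mz^{\sigma_m}$ for some sign $\sigma_m$. Elements with different indices $m$ commute, and all of them commute with $e_{ij}(1)$. So the elements $u_m\df x_my_m$ and $z$ commute, and
\[
x_m^ty_m^t=u_m^tz^{\sigma_mt(t-1)/2},\qquad t\in\Z.
\]
Looking at the entries in the positions $(i,m)$, we see that the $u_m$ and $z$ form a basis of a free abelian group. With the notation of Lemma \ref{lem-paraboloid},
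\[
W\df U_{ij}(c)-U_{ij}(c+1)=U_{ij}(c-\ell)*(U_N-U_{2N}).
\]
For $t\in\{0,\ldots,N-1\}^k$, put $x^t\df\prod_mx_m^{t_m}$ and $y^t\df\prod_my_m^{t_m}$. These are words of length at most $kN$, so the second assumption gives
\[
\norm{L*\delta_{x^t}*W*\delta_{y^t}*R-L*W*R}_1\lesssim N4^{-\ell}=2^{-\ell}.
\]
The average over $t$ of the first term is $L*U_{ij}(c-\ell)*\big(\nu*(U_N-U_{2N})\big)*R$. By Lemmas \ref{lem-projection} and \ref{lem-paraboloid}, its norm $\norm{\cdot}_\pi$ is $O(2^{-\varepsilon\ell})$.
\end{proof}

\subsection{Products of random triangular matrices}

Let $\ell\geq1$ be an integer. We say that $a=(a_1,\ldots,a_n)$ is $\ell$-admissible if $a_1=0$ and $a_j\in\{4^j\ell,2\cdot4^j\ell\}$ for $j\geq2$. Then $a_m-a_i\geq8\ell$ whenever $i<m$. Let $L_a$ be the uniform probability measure on the upper unitriangular matrices $g\in\Gamma$ such that $0\leq g_{ij}<2^{a_j}$ for $i<j$. Let $R_a$ be its image under transposition.

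Suppose $i<m$. Right multiplication by $e_{im}(t)$ adds $t$ times the column $i$ to the column $m$. Conditioning on the column $i$, and then transposing, we obtain
\begin{equation}\label{invariance}
\norm{L_a*\delta_{e_{im}(t)}-L_a}_1=\norm{\delta_{e_{mi}(t)}*R_a-R_a}_1\leq2n|t|\,2^{a_i-a_m}.
\end{equation}

\begin{prop}\label{prop-column}
Let $a,a',b$ be $\ell$-admissible, where $a$ and $a'$ differ at a single index $j$. Then
\[
\norm{L_a*R_b-L_{a'}*R_b}_\pi\lesssim\ell\,2^{-\varepsilon\ell}.
\]
\end{prop}

\begin{proof}
Put $V(c)\df U_{1j}(c)*\cdots*U_{j-1,j}(c)$, a product of commuting measures, and $c_*\df3\cdot4^j\ell$.

\smallskip\noindent\textit{Step 1: insertion of a large column.} We claim that
\begin{equation}\label{insertion}
\norm{L_a*R_b-L_a*V(c_*)*R_b}_\pi\lesssim\ell\,2^{-\varepsilon\ell}.
\end{equation}
By \eqref{invariance}, we have $\norm{L_a*V(2\ell)-L_a}_1\lesssim2^{-6\ell}$. Let $2\ell\leq c<c_*$. The difference $L_a*(V(c)-V(c+1))*R_b$ is the sum over $i<j$ of the terms $L*(U_{ij}(c)-U_{ij}(c+1))*R$, where
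\[
L=L_a*U_{1j}(c+1)*\cdots*U_{i-1,j}(c+1),\qquad R=U_{i+1,j}(c)*\cdots*U_{j-1,j}(c)*R_b.
\]
We apply Lemma \ref{lem-entry} with the following choices.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc}
&m<i&i<m<j&m>j\\ \hline
x_m&e_{mj}(2^{c-2\ell})&e_{im}(2^\ell)&e_{im}(2^{c-\ell})\\
y_m&e_{im}(2^\ell)&e_{mj}(2^{c-2\ell})&e_{mj}(1)
\end{array}
\]
The first assumption is clear, and we check the second one. The element $e_{mj}(2^{c-2\ell})$ moves $U_{mj}(c)$ and $U_{mj}(c+1)$ by at most $2\cdot4^{-\ell}$ in $\ell^1$. One of these measures is a factor of $L$ if $m<i$, and of $R$ if $i<m<j$.

The other elements $x_m$ are upper triangular and commute with the factors of $L$ following $L_a$. The other elements $y_m$ are lower triangular and commute with the factors of $R$ preceding $R_b$. So \eqref{invariance} applies to all of them. It gives the bound $2n2^{-7\ell}$ when the parameter is $1$ or $2^\ell$. For $e_{im}(2^{c-\ell})$ with $m>j$, it is enough to note that
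\[
c+a_i-a_m\leq(3\cdot4^j+2\cdot4^{j-1}-4^{j+1})\ell\leq-8\ell.
\]
Thus each term has norm $O(2^{-\varepsilon\ell})$. There are $O(\ell)$ pairs $(c,i)$, and \eqref{insertion} follows. The same estimate holds for $a'$.

\smallskip\noindent\textit{Step 2: the large column erases the old one.} Let $g$ be in the support of $L_a$. Denote by $g_0$ its upper left block of size $j-1$, and by $h\in\Z^{j-1}$ the part of its column $j$ above the diagonal. Right multiplication by $\prod_{i<j}e_{ij}(v_i)$ replaces $h$ by $g_0(v+g_0^{-1}h)$ and leaves the other entries unchanged. By Cramer's rule, the integer vector $g_0^{-1}h$ has entries of modulus at most
\[
n!\,2^{a_2+\cdots+a_j}\leq n!\,2^{\frac83\cdot4^j\ell}\leq n!\,2^{c_*-\ell}.
\]
Under $V(c_*)$, the vector $v$ is uniform in $\{0,\ldots,2^{c_*}-1\}^{j-1}$. Hence $\norm{\delta_g*V(c_*)-\delta_{\tilde g}*V(c_*)}_1\lesssim2^{-\ell}$, where $\tilde g$ is obtained from $g$ by replacing $h$ by $0$. The same holds for $a'$, and $\tilde g$ has the same law under $L_a$ and under $L_{a'}$. We deduce that
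\[
\norm{L_a*V(c_*)-L_{a'}*V(c_*)}_1\lesssim2^{-\ell}.
\]
Together with \eqref{insertion} for $a$ and for $a'$, this proves the proposition.
\end{proof}

\subsection{Failure of the approximation property}

\begin{thm}\label{thm-Banach}
Let $n\geq3$. Suppose $1<p<\infty$ and $|\frac1p-\frac12|>\frac1{2n-2}$. Then the Banach space $\L^p(\VN(\SL_n(\Z)))$ fails the AP.
\end{thm}

\begin{proof}
By duality, we can assume $p>2$, that is, $p>2+\frac2{n-2}$. Transposition sends $L_a*R_b$ to $L_b*R_a$. By Lemma \ref{lem-projection}, the estimate of Proposition \ref{prop-column} therefore also holds when one coordinate of $b$ is changed.

Let $\mu_\ell\df L_a*R_a$, where $a_j=4^j\ell$ for $j\geq2$. We can pass from $\mu_\ell$ to $\mu_{2\ell}$ by $2(n-1)$ changes of one coordinate, through $\ell$-admissible parameters. Thus $\norm{\mu_\ell-\mu_{2\ell}}_\pi\lesssim\ell\,2^{-\varepsilon\ell}$. Consequently, the sequence $(\mathcal D(\mu_{2^i}))_i$ converges to some $\xi$ in $\L^p(\VN(\Gamma))\hat\otimes\L^{p^*}(\VN(\Gamma))$. For any bounded operator $T$, we have
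\[
\langle T,\xi\rangle=\lim_{i\to\infty}\sum_{s\in\Gamma}\mu_{2^i}(s)\varphi_T(s).
\]
In particular, $\langle\Id,\xi\rangle=1$. If $T=\langle\cdot,y\rangle x$ has rank one, then $\varphi_T(s)=\tau(\lambda_sy)\tau(x\lambda_s^*)$. This function vanishes at infinity, since $x\in\L^2(\VN(\Gamma))$ and $y\in\L^1(\VN(\Gamma))$. The probability measures $\mu_\ell$ satisfy $\sup_s\mu_\ell(s)\leq\sup_sL_a(s)\leq2^{-\ell}$. Hence $\langle T,\xi\rangle=0$, and $\L^p(\VN(\Gamma))$ fails the AP.
\end{proof}

\end{document}
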